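\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Ab}{\mathbb{A}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Hb}{\mathbb{H}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\nf}{\mathfrak{n}}
\newcommand{\pf}{\mathfrak{p}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
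\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\AI}{\mathrm{AI}}
\newcommand{\As}{\mathrm{As}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\pmat}[4]{\begin{pmatrix} #1 & #2\\ #3 & #4 \end{pmatrix}}

\begin{document}
\title[Rational equivalence of CM cycles]{Rational equivalence of CM cycles on Hilbert modular surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bloch and Beilinson predict that all algebraic points of a Hilbert modular surface are rationally equivalent. We prove the resulting prediction for the Galois orbits of the points with biquadratic complex multiplication: each orbit is rationally equivalent to a multiple of a cusp. This holds for every real quadratic field, in full level and in a family of squarefree levels. As an application, the product of two Hirzebruch--Zagier divisors in the Chow group is determined by its degree.
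\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a real quadratic field with ring of integers $\Oc$ and discriminant $D$. A congruence subgroup $\Gamma \subset \SL_2(F)$ defines a Hilbert modular surface $X = \Gamma \backslash \Hb^2$. Adding the cusps and resolving the singularities gives a smooth projective surface $Y$ with trivial Albanese variety. Its geometric genus is usually positive, and then the Chow group $\CH_0(Y)$ of zero-cycles over $\Cb$ is infinite dimensional by a theorem of Mumford \cite{Mu69}. In contrast, the conjectures of Bloch and Beilinson \cite{Bl84, Be87} imply that all points of $Y(\overline{\Qb})$ have the same class in $\CH_0(Y)$. To our knowledge, this has not been established for any regular surface of positive geometric genus.

The most accessible algebraic points of $X$ are those in which the curves $T_m$ of Hirzebruch and Zagier meet. The intersection numbers of these curves were computed in \cite{HZ76}. We show that the intersection cycles contain no further information. Let $\widetilde{X}$ be the compactification of $X$ in which only the cusps are resolved. All points of $\widetilde{X} \setminus X$ have the same class $c$ (see Lemma \ref{lemma:cusps}).

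\begin{thm}
\label{thm:HZ}
Let $F$ be any real quadratic field and $\Gamma = \SL_2(\Oc)$. For all $m, n \geq 1$, the closures of the Hirzebruch--Zagier divisors satisfy
\[
T_m \cdot T_n = \deg(T_m \cdot T_n) \, c \qquad \text{in } \CH_0(\widetilde{X})_\Qb.
\]
\end{thm}

This is an analogue of the theorem of Beauville and Voisin \cite{BV04} on products of divisors on a K3 surface. Their proof uses that rational curves generate the Picard group. Our surfaces are of general type for all but finitely many $F$, and the curves $T_m$ have unbounded genus.

The intersection cycle of $T_m$ and $T_n$ consists of many Galois orbits, and we can treat each orbit separately. We can also allow some level. Let $\af$ be a fractional ideal of $F$, and let $\nf \subset \Oc$ be an ideal \emph{whose norm is squarefree and prime to $D$}. Put
\begin{equation}
\label{eq:Gamma}
\Gamma = \left\{ \pmat{\alpha}{\beta}{\gamma}{\delta} \in \SL_2(F) : \alpha, \delta \in \Oc, \ \beta \in \af^{-1}, \ \gamma \in \af\nf \right\}.
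\end{equation}
Then $X$ has a canonical model over $\Qb$, and a point $z \in X$ corresponds to an abelian surface $A_z$ with multiplication by $\Oc$. We call $z$ a \emph{small CM point} if $A_z$ is isogenous to the square of an elliptic curve with complex multiplication. These are the CM points with biquadratic CM field, and they are dense in $X$.

\begin{thm}
\label{thm:CM}
Let $\Gamma$ be as in \eqref{eq:Gamma}, and let $z_1, \dots, z_d$ be the conjugates over $\Qb$ of a small CM point of $X$. Then
\[
[z_1] + \dots + [z_d] = d \cdot c \qquad \text{in } \CH_0(Y).
\]
\end{thm}

\begin{rmk}
Thus the Bloch--Beilinson conjecture over $\Qb$ holds for zero-cycles supported on cusps and small CM points. We do not prove the full conjecture. In particular, we do not separate the points within a Galois orbit, and we do not treat other CM points or arbitrary levels (see Remark \ref{rmk:level}). The proof uses Arthur's classification \cite{Ar13} for $\Sp_4$ and its extension \cite{GT19} to $\GSp_4$, and so it rests on the same foundations as these works.
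\end{rmk}

The closest earlier result is the modularity of Kudla's generating series of special cycles, proved by Borcherds \cite{Bo99} for divisors and by Zhang \cite{Zh09} and Bruinier and Raum \cite{BR15} in higher codimension. For zero-cycles on $X$ it produces Siegel modular forms of genus two and weight two. It shows that the coefficients of each series span a finite dimensional space, and we prove that this space is zero in $\CH_0(X)_\Cb$. The reason is a sign. The series transform like the theta series of a positive definite quaternary space, but no rational quadratic space has the required localizations. Such \emph{incoherent} collections of local spaces were introduced by Kudla \cite{Ku97b}. In genus one they do give rise to non-zero cusp forms, as in the theorem of Gross, Kohnen and Zagier \cite{GKZ87}. In genus two we exclude this by means of the results of Kudla, Rallis and Soudry \cite{KRS92, KR94} on poles of the standard $L$-function.

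The main task is to produce the pole. It would be easy to find if the Hecke eigenvalues on $\CH_0(X)$ were known to be those of Hilbert modular forms, but we have no such information about the Chow group. We use instead the ramification of the Siegel modular form.

Representation theory has been used to prove vanishing in Chow groups by Qiu and Zhang \cite{QZ24}, for diagonal cycles on triple products of curves. Heegner points were used by Prasanna and Srinivas to obtain rational equivalences on some products of elliptic curves; see \cite{Lo20, GL24} for this and for further results on products.

Section \ref{sec:setup} introduces the special cycles and shows that the degenerate ones vanish. Section \ref{sec:main} contains the main result (Theorem \ref{thm:main}) and the proof of Theorem \ref{thm:CM}. Theorem \ref{thm:HZ} is derived in Section \ref{sec:HZ}. Section \ref{sec:example} gives an application to rational points on modular Jacobians, with an example.

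\section{Setup}
\label{sec:setup}

Chow groups are taken over $\Cb$. A subscript $\Qb$ or $\Cb$ denotes extension of coefficients.

\subsection{Hilbert Modular Surfaces.}
We refer to \cite{vdG88} for the facts in this subsection. Write $\nu \mapsto \nu'$ for the conjugation of $F$, and $\chi$ for the quadratic character attached to $F$. The space
\[
V = \left\{ x = \pmat{a}{\nu}{\nu'}{b} : a, b \in \Qb, \ \nu \in F \right\}, \qquad Q(x) = \det x,
\]
has signature $(2,2)$ and discriminant character $\chi$. The algebraic group $G$ over $\Qb$ with
\[
G(\Qb) = \{ g \in \GL_2(F) : \det g \in \Qb^\times \}
\]
acts on $V$ by $g \cdot x = \det(g)^{-1} g \, x \, {}^t g'$. This identifies $G$ with $\mathrm{GSpin}(V)$, and $G(\Qb_p) \to \SO(V_p)$ is surjective for every prime $p$. The space $\Dc$ of oriented negative planes in $V_\Rb$ is the union of $\Hb^2$ and its complex conjugate. Let $K = \prod_p K_p \subset G(\Ab_f)$ be the group of matrices with determinant in $\widehat{\Zb}^\times$ whose entries satisfy the conditions in \eqref{eq:Gamma} at every prime. Then
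\[
X = G(\Qb) \backslash \Dc \times G(\Ab_f) / K.
\]
Let $\Lc_1, \Lc_2 \in \Pic(X)_\Qb$ be the classes of the bundles of modular forms of weights $(1,0)$ and $(0,1)$. The tautological bundle on $\Dc$ has class $\Lc = \Lc_1 + \Lc_2$.

Let $X^*$ be the Baily--Borel compactification, and let $Y \to \widetilde{X} \to X^*$ be the resolutions from the introduction. Their non-trivial fibers are connected unions of rational curves. Therefore
\[
\CH_0(Y) = \CH_0(\widetilde{X}) = \CH_0(X^*),
\]
and every point $z \in X^*$ has a class $[z]$ in this group. The quotient by the classes of the cusps is $\CH_0(X)$. Since $H^1(Y, \Qb) = 0$, the group $\CH_0(Y)$ is torsion-free by Rojtman's theorem \cite{Ro80}.

\subsection{Cusps and Modular Curves.}
Let $\Hb_0 \subset \Hb^2$ be the diagonal. By a \emph{modular curve} on $X$ we mean the image of $g\Hb_0$ for some $g \in \GL_2(F)$ with totally positive determinant. It is the image of a finite map $\Gamma(N) \backslash \Hb \to X$ for a suitable $N$, and this map extends to the cusps.

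\begin{lemma}
\label{lemma:cusps}
All cusps of $X^*$ have the same class $c \in \CH_0(Y)$.
\end{lemma}

\begin{proof}
Two distinct points of $\Pb^1(F)$ can be written as $g\infty$ and $g0$ with $g \in \SL_2(F)$. The corresponding cusps of $X^*$ are then images of cusps of one curve $\Gamma(N) \backslash \Hb$. Their difference is torsion by the Manin--Drinfeld theorem, and hence zero.
\end{proof}

\begin{lemma}
\label{lemma:Hodge}
Let $C$ be a modular curve on $X$. For $i = 1, 2$ we have $\Lc_i \cdot C = 0$ and $\Lc_i \cdot \Lc = 0$ in $\CH_0(X)_\Qb$.
\end{lemma}

\begin{proof}
The pullback of $\Lc_i$ to $\Gamma(N) \backslash \Hb$ is the bundle of modular forms of weight one. Its twelfth power is trivialized by the discriminant function, so $\Lc_i \cdot C = 0$.

It remains to write $\Lc$ as a combination of modular curves. Restrict Igusa's cusp form of weight ten along a modular embedding of $\Hb^2$ into the Siegel upper half space. This gives a Hilbert modular form $\Psi$ of weight $(10,10)$ for a group commensurable with $\Gamma$. Igusa's form vanishes exactly at the products of elliptic curves. Hence $\Psi \neq 0$, and $\Psi(z) = 0$ implies that $A_z$ contains an elliptic curve $E$. In that case the induced map $E \otimes_\Zb \Oc \to A_z$ is an $\Oc$-linear isogeny, so $z$ lies on one of the countably many curves $g\Hb_0$. The product of the finitely many $\Gamma$-translates of $\Psi$ is therefore a form of positive parallel weight for $\Gamma$ whose divisor is a sum of modular curves.
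\end{proof}

\subsection{Special Cycles.}
\label{subsec:cycles}
We follow \cite{Ku97a}. Let $U \subset V$ be a positive definite subspace, $G_U \subset G$ its pointwise stabilizer, and $\Dc_U = \{ z \in \Dc : z \perp U \}$. For $g \in G(\Ab_f)$, the map
\[
G_U(\Qb) \backslash \Dc_U \times G_U(\Ab_f) / (G_U(\Ab_f) \cap gKg^{-1}) \to X, \qquad [z, h] \mapsto [z, hg],
\]
defines a cycle $Z(U,g)$ of codimension $\dim U$.

If $\dim U = 1$, then $Z(U,g)$ is the image of a Shimura curve over $\Qb$, which may be compact. Its components are defined over abelian extensions of $\Qb$.

\begin{prop}
\label{prop:degenerate}
If $\dim U = 1$, then $\Lc \cdot Z(U,g) = 0$ in $\CH_0(X)_\Qb$.
\end{prop}

\begin{proof}
Harder, Langlands and Rapoport \cite{HLR86} proved that the Tate classes of a Hilbert modular surface over abelian extensions of $\Qb$ are spanned by the modular curves, the classes $\Lc_1, \Lc_2$, and the exceptional curves of the resolution; see also \cite[Chapter XI]{vdG88}. They work with the group $\GL_2$ over $F$. As $X$ is finitely covered by a component of one of their surfaces, the result applies to the preimage of $Z(U,g)$ there. For divisors on these surfaces, homological and rational equivalence agree up to torsion. Pushing forward, we find that $Z(U,g)$ is a combination of modular curves and $\Lc_1, \Lc_2$ in $\Pic(X)_\Qb$. Now apply Lemma \ref{lemma:Hodge}.
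\end{proof}

If $\dim U = 2$, then $\Dc_U$ consists of two conjugate points, and $G_U$ is the multiplicative group of an imaginary quadratic field $k$. By Shimura reciprocity, the absolute Galois group of $k$ acts transitively on each of the two halves of $Z(U,g)$, and complex conjugation interchanges the halves (cf.\ \cite{BY09}). So $Z(U,g)$ is a positive multiple of a single Galois orbit over $\Qb$. The Picard number of $A_z$ is $2 + \dim (V \cap z^\perp)$, and it equals $4$ exactly when $z$ is a small CM point. Hence the orbits arising in this way are exactly those of the small CM points.

Let $S(V(\Ab_f)^r)$ be the space of Schwartz functions, and let $\varphi \in S(V(\Ab_f)^r)^K$. For a positive semi-definite symmetric rational $r \times r$ matrix $T$, choose $x \in V^r$ with moment matrix $T$ whose components span a positive definite subspace $U$. Set
\begin{equation}
\label{eq:ZT}
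Z(T, \varphi) = (-\Lc)^{r - \dim U} \cdot \sum_{g \in G_U(\Ab_f) \backslash G(\Ab_f)/K} \varphi(g^{-1}x) \, Z(U,g) \in \CH^r(X)_\Cb,
\end{equation}
and $Z(T,\varphi) = 0$ if there is no such $x$. For positive definite $T$, the $K$-orbits on the closed set of tuples in $V(\Ab_f)^r$ with moment matrix $T$ are compact and open. So every $Z(U,g)$ is of the form $Z(T,\varphi)$.

\section{Siegel modular forms and the main result}
\label{sec:main}

\subsection{Weil representation and generating series.}
\label{subsec:series}
The group $\Sp_4(\Ab_f)$ acts on $S(V(\Ab_f)^2)$ by the Weil representation $\omega$, which commutes with the linear action of $\Or(V)(\Ab_f)$. For a linear form $\lambda$ on $\CH_0(X)_\Cb$ and $\varphi \in S(V(\Ab_f)^2)^K$, put
\[
f_{\lambda, \varphi}(\tau) = \sum_{T \geq 0} \lambda(Z(T,\varphi)) \, e^{2\pi i \, \mathrm{tr}(T\tau)},
\]
with $\tau$ in the Siegel upper half space of genus two. The modularity theorem of \cite{Zh09, BR15}, in the adelic form of \cite[Theorem 1.2]{YZZ09}, says that this series converges and that
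\begin{equation}
\label{eq:adelic}
g \mapsto \left( f_{\lambda, \omega(g_f)\varphi} \mid_2 g_\infty \right)(i 1_2), \qquad g \in \Sp_4(\Ab),
\end{equation}
is left invariant under $\Sp_4(\Qb)$.

Let $\Sc_2$ be the space of cusp forms on $\Sp_4(\Ab)$ that come from holomorphic Siegel cusp forms of weight two and arbitrary level.

\begin{prop}
\label{prop:cuspidal}
For every $\lambda$, formula \eqref{eq:adelic} defines an $\Sp_4(\Ab_f)$-equivariant map $S(V(\Ab_f)^2)^K \to \Sc_2$.
\end{prop}

\begin{proof}
Only cuspidality needs proof. By Lemma \ref{lemma:Hodge} and Proposition \ref{prop:degenerate}, we have $Z(T,\varphi) = 0$ whenever $\det T = 0$. This holds for all $\varphi$, and therefore at every cusp.
\end{proof}

\subsection{Local theta correspondence at a prime}
Let $p$ be a prime and $W_p$ the Weil group of $\Qb_p$. The local Langlands correspondence of \cite{Ar13} attaches parameters
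\[
\rho_\Pi : W_p \times \SL_2(\Cb) \to \SO_5(\Cb), \qquad \rho_\pi : W_p \times \SL_2(\Cb) \to \Or_4(\Cb)
\]
to irreducible representations $\Pi$ of $\Sp_4(\Qb_p)$ and $\pi$ of $\Or(V_p)$. Here $\rho_\pi$ depends only on the restriction of $\pi$ to $\SO(V_p)$. For a parameter $\rho$ put
\[
\rho^{ss}(w) = \rho \left( w, \diag(|w|^{1/2}, |w|^{-1/2}) \right).
\]
Note that $\rho$ and $\rho^{ss}$ agree on the inertia group, and that a tempered parameter is determined by $\rho^{ss}$. Write the maximal $\Pi$-isotypic quotient of $S(V_p^2)$ as $\Pi \otimes \Theta(\Pi)$. We use the following results.

\begin{enumerate}[(a)]
\item The representation $\rho^{ss}$ is compatible with parabolic induction, so it depends only on the supercuspidal support \cite{Mo17}.
\item If $\Theta(\Pi) \neq 0$, then it has finite length and a unique irreducible quotient $\theta(\Pi)$ \cite{GT16}. We have $\rho_\Pi = (\rho_{\theta(\Pi)} \oplus 1) \otimes \chi_p$ \cite[Theorem C.5]{GI14}.
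\item If $\Pi$ is tempered, then so is every irreducible subquotient of $\Theta(\Pi)$ \cite[Proposition 5.5]{AG17}.
\item The dimensions in which $\Pi$ first occurs in the two Witt towers of even dimensional spaces with character $\chi_p$ add up to $12$ \cite{SZ15}. In particular, $\Pi$ occurs for at most one quaternary space with character $\chi_p$.
\end{enumerate}

\begin{lemma}
\label{lemma:finite}
Suppose that $\Pi$ is an irreducible quotient of $S(V_p^2)^{K_p}$.
\begin{enumerate}[(i)]
\item The parameter $\rho_\Pi$ contains $\chi_p$, and inertia acts on $\rho_\Pi \otimes \chi_p$ by $1^{\oplus 4} \oplus \chi_p$.
\item If $\Pi$ is tempered, then the restriction of $\rho_\Pi$ to $\SL_2(\Cb)$ has no irreducible summand of dimension three.
\end{enumerate}
\end{lemma}

\begin{proof}
By assumption $\Theta(\Pi)^{K_p} \neq 0$. So some irreducible subquotient $\pi$ of $\Theta(\Pi)$ has a non-zero $K_p$-fixed vector. Since $\Theta(\Pi)$ is indecomposable by (b), the representations $\pi$ and $\theta(\Pi)$ have the same supercuspidal support. By (a),
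\begin{equation}
\label{eq:ss}
\rho_\pi^{ss} = \rho_{\theta(\Pi)}^{ss}.
\end{equation}

Let $F_p = F \otimes \Qb_p$, and let $F_p^1$ be its group of elements of norm one. The diagonal torus of $\SO(V_p)$ is identified with $\Qb_p^\times \times F_p^1$ by $\diag(s,t) \mapsto (s'/t, t'/t)$. As $K_p$ contains an Iwahori subgroup, a constituent of $\pi|_{\SO(V_p)}$ lies in the principal series of a character $(\mu, \xi)$ that is trivial on the diagonal matrices in $K_p$. This means that $\mu$ and the character $\xi_F(t) = \xi(t'/t)$ of $F_p^\times$ are unramified. We have
\[
\rho_\pi^{ss} = \mu \oplus \mu^{-1} \oplus \mathrm{Ind}_{F_p}^{\Qb_p} \xi_F,
\]
on which inertia acts by $1^{\oplus 3} \oplus \chi_p$. Now (i) follows from (b) and \eqref{eq:ss}.

Suppose that $\Pi$ is tempered. By (c) and \eqref{eq:ss} we have $\rho_\pi = \rho_{\theta(\Pi)}$. If (ii) fails, then $\rho_\pi$ has a three-dimensional irreducible summand for $\SL_2(\Cb)$, so it is the parameter of a twist of the Steinberg representation. The pullback of $\pi$ to $\prod_{\pf \mid p} \SL_2(F_\pf)$ is then a multiple of the tensor product of the Steinberg representations. By our assumption on $\nf$, some $\pf \mid p$ does not divide $\nf$. For this $\pf$, the group $K_p$ contains a maximal compact subgroup of $\SL_2(F_\pf)$. Such a subgroup fixes no non-zero vector of the Steinberg representation, which is a contradiction.
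\end{proof}

\subsection{The real place}
Let $\Pi_\infty$ be the irreducible Harish-Chandra module of $\Sp_4(\Rb)$ generated by a holomorphic vector of weight two. Its $\mathrm{U}(2)$-types have highest weights of the form $(2+2i, 2+2j)$ with $i \geq j \geq 0$. Its infinitesimal character is $(1,0)$, which becomes $(1,0,0,0,-1)$ in the standard representation of the dual group.

\begin{lemma}
\label{lemma:real}
The module $\Pi_\infty$ is not a quotient of the Weil representation attached to a real quadratic space of signature $(1,1)$ or $(2,2)$.
\end{lemma}

\begin{proof}
The Fock model for signature $(r,r)$ is the space of polynomials in two $r \times 2$ matrices $u$ and $w$. The group $\mathrm{U}(2)$ acts on the linear forms in $u$ by copies of the standard representation, and on those in $w$ by copies of its dual. For $r = 1$ all highest weights have second entry at most $0$, so the type $(2,2)$ does not occur.

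Let $r = 2$. The degree of a $\mathrm{U}(2)$-type is the least degree of a polynomial in which it occurs. A type $(a,b)$ has degree at least $|a+b|$. The polynomials of degree four and type $(2,2)$ are the multiples of $\det(u)^2$. So $(2,2)$ is the type of least degree in $\Pi_\infty$. By \cite[Lemma 4.1]{Ho89}, a type of least degree in an irreducible quotient of the Fock model occurs in that degree in the space of joint harmonics. But $\det(u)^2$ is not harmonic, since
\[
\left( \frac{\partial^2}{\partial u_{11}^2} + \frac{\partial^2}{\partial u_{21}^2} \right) \det(u)^2 = 2 (u_{12}^2 + u_{22}^2). \qedhere
\]
\end{proof}

\subsection{Main Theorem.}

\begin{thm}
\label{thm:main}
Every $\Sp_4(\Ab_f)$-equivariant map $S(V(\Ab_f)^2)^K \to \Sc_2$ is zero. Consequently
\[
Z(T, \varphi) = 0 \qquad \text{in } \CH_0(X)_\Cb
\]
for all $2 \times 2$ matrices $T$ and all $\varphi \in S(V(\Ab_f)^2)^K$.
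\end{thm}

The second assertion follows from the first and Proposition \ref{prop:cuspidal}, because $\lambda$ is arbitrary. Suppose that the first assertion is false. The space $\Sc_2$ is unitary and admissible, hence semisimple. So there is an irreducible cuspidal representation $\Pi = \Pi_\infty \otimes \bigotimes_p \Pi_p$ of $\Sp_4(\Ab)$, with $\Pi_\infty$ as above, such that
\begin{equation}
\label{eq:quotient}
\Pi_p \text{ is a quotient of } S(V_p^2)^{K_p} \text{ for every } p.
\end{equation}
We fix such a $\Pi$ and derive a contradiction.

\subsection{Standard $L$-function and Proof of Main Theorem}
By \cite[Theorem 1.5.2]{Ar13}, the representation $\Pi$ has a global parameter
\[
\psi = \sigma_1[d_1] \boxplus \dots \boxplus \sigma_t[d_t], \qquad \sum_i n_i d_i = 5.
\]
Here $\sigma_i$ is a unitary self-dual cuspidal representation of $\GL_{n_i}(\Ab)$, which is orthogonal for odd $d_i$ and symplectic for even $d_i$. The pairs $(\sigma_i, d_i)$ are distinct, and $\psi$ has trivial determinant. Each $\Pi_v$ lies in the local packet of $\psi_v$. We need the following consequences.
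\begin{itemize}
\item The Satake parameters of $\Pi_p$ for almost all $p$, and the infinitesimal character of $\Pi_\infty$, are those given by $\psi$.
\item For every $p$, the parameters $\psi_p$ and $\rho_{\Pi_p}$ agree on inertia (see \cite[\S 4]{Moe09} if some $d_i > 1$).
\item If $\psi_p$ is a tempered Langlands parameter, then $\Pi_p$ is tempered and $\rho_{\Pi_p} = \psi_p$.
\end{itemize}
In particular, Lemma \ref{lemma:finite}(i) gives
\begin{gather}
\text{$-1$ is a Satake eigenvalue of $\psi$ at almost all $p$ inert in $F$,} \label{eq:inert} \\
\text{inertia at $p$ acts on $\psi_p \otimes \chi_p$ by $1^{\oplus 4} \oplus \chi_p$, for every $p$.} \label{eq:inertia}
\end{gather}

We write $\AI$ for automorphic induction from $F$ to $\Qb$. We will use that the cuspidal summands of an isobaric representation are determined by almost all of its local components \cite{JS81}.

\begin{lemma}
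\label{lemma:induced}
Suppose that all $d_i = 1$, and view $\psi$ as an isobaric representation of $\GL_5(\Ab)$. Then either $\chi$ is a summand of $\psi$, or $\AI(\xi)$ is a summand of $\psi$ for some Hecke character $\xi$ of $F$.
\end{lemma}

\begin{proof}
Extend $\Pi$ to a cuspidal representation of $\GSp_4(\Ab)$, with central character $\kappa$. By \cite{GT19} it has a weak transfer to an isobaric representation $\Sigma$ of $\GL_4(\Ab)$. For almost all $p$, the Satake eigenvalues of $\Sigma$ and $\psi$ have the form
\[
\{ a, \ b, \ e/b, \ e/a \} \quad \text{and} \quad \{ (ab/e)^{\pm 1}, \ (a/b)^{\pm 1}, \ 1 \}, \qquad e = \kappa_p(p).
\]
If $p$ is inert, then \eqref{eq:inert} gives $a = -b$ or $a = -e/b$. In both cases the first multiset is stable under multiplication by $-1$. Hence $\Sigma \cong \Sigma \otimes \chi$.

Each cuspidal summand of $\Sigma$ is either fixed by this twist or paired with its twist. By \cite[Chapter 3]{AC89}, we get $\Sigma = \AI(\pi)$ for an isobaric representation $\pi$ of $\GL_2(\Ab_F)$. Let $\xi$ be the central character of $\pi$ divided by $\kappa \circ \mathrm{N}_{F/\Qb}$. The Asai transfer $\As(\pi)$ is an isobaric representation of $\GL_4(\Ab)$. This is proved in \cite{Ra02} for cuspidal $\pi$, and otherwise $\As(\pi)$ is a sum of two characters and an induced character. Computing the exterior square of the Satake parameters of $\Sigma$ in two ways gives
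\[
1 \boxplus \psi = \left( \As(\pi) \otimes \chi\kappa^{-1} \right) \boxplus \AI(\xi).
\]
If the trivial character is a summand of $\AI(\xi)$, then $\AI(\xi) = 1 \boxplus \chi$, and $\chi$ is a summand of $\psi$. Otherwise $\AI(\xi)$ is a summand of $\psi$.
\end{proof}

\begin{lemma}
\label{lemma:exclude}
The second alternative in Lemma \ref{lemma:induced} does not occur.
\end{lemma}

\begin{proof}
Suppose it does. Since $\AI(\xi) \cong \AI(\xi) \otimes \chi$, we can write
\[
\psi \otimes \chi = \AI(\xi) \boxplus \sigma,
\]
where $\xi$ is unitary and $\sigma$ is a sum of distinct orthogonal cuspidal representations of total degree three.

We claim that $\sigma$ is unramified at every prime $p$. First, inertia acts trivially on the parameter of $\sigma_p$. For $p \nmid D$ this is immediate from \eqref{eq:inertia}. For $p \mid D$, inertia cannot act trivially on the parameter of $\AI(\xi)_p$, because this parameter is invariant under the ramified twist by $\chi_p$. So it contains the only non-trivial character in \eqref{eq:inertia}.

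If $\sigma_p$ is ramified, then $\SL_2(\Cb)$ must therefore act non-trivially on its parameter. The parameter is orthogonal of dimension three, so $\SL_2(\Cb)$ acts irreducibly, and $\sigma_p$ is a quadratic twist of the Steinberg representation. Then $\psi_p$ is tempered, so $\Pi_p$ is tempered with parameter $\psi_p$. This contradicts Lemma \ref{lemma:finite}(ii) and proves the claim.

Every non-trivial quadratic character of $\Qb$ is ramified at some prime. An orthogonal cuspidal representation of $\GL_2(\Ab)$ has such a central character, so it cannot be a summand of $\sigma$. Nor can $\sigma$ be a sum of three distinct characters of order at most two. Hence $\sigma$ is a cuspidal representation of $\GL_3(\Ab)$ of level one with trivial central character.

As $F$ is real, $\AI(\xi)_\infty$ is induced from two unitary characters of $\Rb^\times$. Its infinitesimal character is thus purely imaginary, and it accounts for two of the zeros in $(1,0,0,0,-1)$. So $\sigma_\infty$ has the infinitesimal character $(1,0,-1)$ of the trivial representation. Being unitary, it has non-zero $(\mathfrak{sl}_3, \SO(3))$-cohomology \cite{SR99}. Then $\sigma$ contributes to the cuspidal cohomology of $\SL_3(\Zb)$ with trivial coefficients. This is impossible, since $H^i(\SL_3(\Zb), \Qb) = 0$ for $i > 0$ \cite{So78}.
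\end{proof}

Let $L^S(s, \Pi, \chi)$ be the standard $L$-function of $\Pi$ twisted by $\chi$, without the factors at a sufficiently large finite set $S$ of places.

\begin{prop}
\label{prop:pole}
The function $L^S(s, \Pi, \chi)$ has a pole at $s = 1$ or at $s = 2$.
\end{prop}

\begin{proof}
Suppose that all $d_i = 1$. Then $\chi$ is one of the $\sigma_i$ by the last two lemmas, so $\zeta^S(s)$ is a factor of
\[
L^S(s, \Pi, \chi) = \prod_i L^S(s, \sigma_i \otimes \chi).
\]
No factor vanishes at $s = 1$ \cite{JS76}, and we obtain a pole there.

Otherwise $\psi$ has one of the shapes
\[
1[5], \qquad \sigma[2] \boxplus 1, \qquad \eta[3] \boxplus \sigma,
\]
where $\eta^2 = 1$ and $\sigma$ is a sum of unitary cuspidal representations of total degree two. In the first case all Satake eigenvalues are positive. In the second case they are $1$ and $\alpha^{\pm 1} p^{\pm 1/2}$, with $p^{-1/2} < |\alpha| < p^{1/2}$ by \cite{JS81}. Both cases contradict \eqref{eq:inert}. In the third case $\eta_p\chi_p$ occurs at least three times in \eqref{eq:inertia}. So $\eta\chi$ is everywhere unramified, and $\eta = \chi$. Then
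\[
L^S(s, \Pi, \chi) = \zeta^S(s-1) \, \zeta^S(s) \, \zeta^S(s+1) \, L^S(s, \sigma \otimes \chi)
\]
has a pole at $s = 2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We apply the following theorem of Kudla and Rallis \cite[Theorem 7.2.5]{KR94}; see also \cite{KRS92}. If $\Pi$ is a cuspidal representation of $\Sp_4(\Ab)$ and $L^S(s, \Pi, \chi)$ has a pole at $s_0 \in \{1, 2\}$, then $\Pi$ has a non-zero theta lift to $\Or(V')$ for some quadratic space $V'$ over $\Qb$ of dimension $6 - 2s_0$ and character $\chi$. We normalize the lift so that each $\Pi_v$ is then a quotient of the Weil representation attached to $V'_v$. (The opposite normalization only changes the sign of the form on $V'$.)

Let $s_0$ be the pole from Proposition \ref{prop:pole}. If $s_0 = 2$, then $V'$ is a multiple of the norm form of $F$, and it has signature $(1,1)$. This contradicts Lemma \ref{lemma:real}.

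If $s_0 = 1$, then $V'$ is quaternary. By \eqref{eq:quotient} and (d), we have $V'_p \cong V_p$ for every prime $p$. By the product formula, $V'$ and $V$ also have the same Hasse invariant at the real place. The determinant of $V'$ is positive, and the signatures $(4,0)$ and $(0,4)$ have the Hasse invariant opposite to that of $(2,2)$. So $V'$ has signature $(2,2)$, which again contradicts Lemma \ref{lemma:real}.
\end{proof}

\begin{rmk}
\label{rmk:level}
The hypothesis on the level enters through Lemma \ref{lemma:finite}. For general $K$, the representation $\sigma$ in the proof of Lemma \ref{lemma:exclude} could be the adjoint lift of a newform of weight two, and our argument gives no information about the corresponding part of the Chow group.
\end{rmk}

\subsection{Proof of Theorem \ref{thm:CM}.}
By Section \ref{subsec:cycles}, a positive multiple of $z_1 + \dots + z_d$ is of the form $Z(T,\varphi)$. By Theorem \ref{thm:main} it vanishes in $\CH_0(X)_\Cb$, and hence in $\CH_0(X)_\Qb$. So $[z_1] + \dots + [z_d]$ is a rational combination of cusps in $\CH_0(Y)_\Qb$. By Lemma \ref{lemma:cusps} it is a multiple of $c$, and the degree shows that it equals $d \cdot c$. The equality holds integrally because $\CH_0(Y)$ is torsion-free. \qed

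\section{Hirzebruch--Zagier divisors}
\label{sec:HZ}

Let $\Gamma$ be as in \eqref{eq:Gamma}. The surface $\widetilde{X}$ has only quotient singularities, so divisors on it can be intersected with rational coefficients. Let $P \subset \Pic(\widetilde{X})_\Qb$ be spanned by the closures of the divisors $Z(U,g)$ with $\dim U = 1$, the curves over the cusps, and the canonical class.

\begin{prop}
\label{prop:BV}
For $C_1, C_2 \in P$, we have $C_1 \cdot C_2 = \deg(C_1 \cdot C_2) \, c$ in $\CH_0(\widetilde{X})_\Qb$.
\end{prop}

\begin{proof}
The kernel of the restriction $\CH_0(\widetilde{X})_\Qb \to \CH_0(X)_\Qb$ is $\Qb c$, so it suffices to show that the product vanishes on $X$. The curves over the cusps restrict to zero, and the canonical class restricts to $2\Lc$. Products involving $\Lc$ vanish by Lemma \ref{lemma:Hodge} and Proposition \ref{prop:degenerate}. For the remaining products we use the formula \cite[Theorem 1.1]{YZZ09}
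\[
Z(m_1, \varphi_1) \cdot Z(m_2, \varphi_2) = \sum_{T} Z(T, \varphi_1 \otimes \varphi_2),
\]
where $T$ runs over the positive semi-definite matrices with diagonal $(m_1, m_2)$. Each term is zero by Theorem \ref{thm:main}.
\end{proof}

For $\Gamma = \SL_2(\Oc)$, the divisor $T_m$ is a multiple of $Z(m/D, \varphi)$, where $\varphi$ is the characteristic function of the completion of the lattice given by $a, b \in \Zb$ and $\nu \in \Oc/\sqrt{D}$. So Theorem \ref{thm:HZ} is a special case of Proposition \ref{prop:BV}.

\section{Modular Curves and Heegner Points.}
\label{sec:example}

Theorem \ref{thm:CM} also has consequences for points without complex multiplication. Take $\nf = \Oc$, and let $\af \subset \Oc$ be an ideal with $\Oc/\af \cong \Zb/N\Zb$. Then $\af \cap \Qb = N\Zb$ and $\af^{-1} \cap \Qb = \Zb$. So the inclusion $\GL_2 \subset G$ induces a morphism
\[
\iota : X_0(N) \to X^*
\]
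over $\Qb$, and with it a homomorphism $\iota_* : J_0(N)(\Cb) \to \CH_0(Y)$. Let $J \subset J_0(N)$ be the largest abelian subvariety whose simple factors over $\Qb$ belong to newforms $f$ with $\mathrm{ord}_{s=1} L(f,s) \leq 1$.

\begin{prop}
\label{prop:MW}
The homomorphism $\iota_*$ vanishes on $J(\Qb)$.
\end{prop}

\begin{proof}
By the theorems of Gross and Zagier \cite{GZ86} and of Kolyvagin and Logachev \cite{KL90}, together with the non-vanishing of suitable quadratic twists \cite{BFH90, Wa85}, the space $J(\Qb) \otimes \Qb$ is spanned by images of traces of Heegner divisors under Hecke operators and degeneracy maps. These are divisors of degree zero, defined over $\Qb$ and supported on CM points and cusps. The map $\iota$ sends CM points to small CM points. So these divisors lie in the kernel of $\iota_*$ by Theorem \ref{thm:CM} and Lemma \ref{lemma:cusps}. The claim follows since $\CH_0(Y)$ is torsion-free.
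\end{proof}

\begin{exmp}
Let $N = 37$, and let $F$ be any real quadratic field in which $37$ is not inert. The curve $X_0(37)$ has genus two. Its Jacobian is isogenous to the product of an elliptic curve of analytic rank zero and the curve $y^2 + y = x^3 - x$ of analytic rank one. Thus $J = J_0(37)$, and the infinite group $J_0(37)(\Qb)$ maps to zero in $\CH_0(Y)$. Consequently, if $x_1, \dots, x_d$ are the conjugates of an arbitrary algebraic point of $X_0(37)$, then
\[
[\iota(x_1)] + \dots + [\iota(x_d)] = d \cdot c.
\]
\end{exmp}

\begin{thebibliography}{99}

\bibitem{Ar13} J. Arthur, \emph{The endoscopic classification of representations: orthogonal and symplectic groups}, Amer. Math. Soc. Colloq. Publ. 61, 2013.

\bibitem{AC89} J. Arthur and L. Clozel, \emph{Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Stud. 120, 1989.

\bibitem{AG17} H. Atobe and W. T. Gan, \emph{Local theta correspondence of tempered representations and Langlands parameters}, Invent. Math. 210 (2017).

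\bibitem{BV04} A. Beauville and C. Voisin, \emph{On the Chow ring of a K3 surface}, J. Algebraic Geom. 13 (2004).

\bibitem{Be87} A. Beilinson, \emph{Height pairing between algebraic cycles}, in: $K$-theory, arithmetic and geometry, Lecture Notes in Math. 1289, 1987.

\bibitem{Bl84} S. Bloch, \emph{Algebraic cycles and values of $L$-functions}, J. Reine Angew. Math. 350 (1984).

\bibitem{Bo99} R. Borcherds, \emph{The Gross--Kohnen--Zagier theorem in higher dimensions}, Duke Math. J. 97 (1999).

\bibitem{BR15} J. H. Bruinier and M. Westerholt-Raum, \emph{Kudla's modularity conjecture and formal Fourier--Jacobi series}, Forum Math. Pi 3 (2015).

\bibitem{BY09} J. H. Bruinier and T. Yang, \emph{Faltings heights of CM cycles and derivatives of $L$-functions}, Invent. Math. 177 (2009).

\bibitem{BFH90} D. Bump, S. Friedberg and J. Hoffstein, \emph{Nonvanishing theorems for $L$-functions of modular forms and their derivatives}, Invent. Math. 102 (1990).

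\bibitem{GI14} W. T. Gan and A. Ichino, \emph{Formal degrees and local theta correspondence}, Invent. Math. 195 (2014).

\bibitem{GT16} W. T. Gan and S. Takeda, \emph{A proof of the Howe duality conjecture}, J. Amer. Math. Soc. 29 (2016).

\bibitem{GL24} E. Gazaki and J. Love, \emph{Torsion phenomena for zero-cycles on a product of curves over a number field}, Res. Number Theory 10 (2024).

\bibitem{GT19} T. Gee and O. Ta\"ibi, \emph{Arthur's multiplicity formula for $\GSp_4$ and restriction to $\Sp_4$}, J. \'Ec. polytech. Math. 6 (2019).

\bibitem{vdG88} G. van der Geer, \emph{Hilbert modular surfaces}, Springer, 1988.

\bibitem{GKZ87} B. Gross, W. Kohnen and D. Zagier, \emph{Heegner points and derivatives of $L$-series II}, Math. Ann. 278 (1987).

\bibitem{GZ86} B. Gross and D. Zagier, \emph{Heegner points and derivatives of $L$-series}, Invent. Math. 84 (1986).

\bibitem{HLR86} G. Harder, R. P. Langlands and M. Rapoport, \emph{Algebraische Zyklen auf Hilbert-Blumenthal-Fl\"achen}, J. Reine Angew. Math. 366 (1986).

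\bibitem{HZ76} F. Hirzebruch and D. Zagier, \emph{Intersection numbers of curves on Hilbert modular surfaces and modular forms of Nebentypus}, Invent. Math. 36 (1976).

\bibitem{Ho89} R. Howe, \emph{Transcending classical invariant theory}, J. Amer. Math. Soc. 2 (1989).

\bibitem{JS76} H. Jacquet and J. Shalika, \emph{A non-vanishing theorem for zeta functions of $\GL_n$}, Invent. Math. 38 (1976).

\bibitem{JS81} H. Jacquet and J. Shalika, \emph{On Euler products and the classification of automorphic representations I, II}, Amer. J. Math. 103 (1981).

\bibitem{KL90} V. Kolyvagin and D. Logachev, \emph{Finiteness of the Shafarevich--Tate group and the group of rational points for some modular abelian varieties}, Leningrad Math. J. 1 (1990).

\bibitem{Ku97a} S. Kudla, \emph{Algebraic cycles on Shimura varieties of orthogonal type}, Duke Math. J. 86 (1997).

\bibitem{Ku97b} S. Kudla, \emph{Central derivatives of Eisenstein series and height pairings}, Ann. of Math. 146 (1997).

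\bibitem{KR94} S. Kudla and S. Rallis, \emph{A regularized Siegel--Weil formula: the first term identity}, Ann. of Math. 140 (1994).

\bibitem{KRS92} S. Kudla, S. Rallis and D. Soudry, \emph{On the degree 5 $L$-function for $\Sp(2)$}, Invent. Math. 107 (1992).

\bibitem{Lo20} J. Love, \emph{Rational equivalences on products of elliptic curves in a family}, J. Th\'eor. Nombres Bordeaux 32 (2020).

\bibitem{Moe09} C. M{\oe}glin, \emph{Comparaison des param\`etres de Langlands et des exposants \`a l'int\'erieur d'un paquet de Langlands}, J. Lie Theory 19 (2009).

\bibitem{Mo17} A. Moussaoui, \emph{Centre de Bernstein dual pour les groupes classiques}, Represent. Theory 21 (2017).

\bibitem{Mu69} D. Mumford, \emph{Rational equivalence of $0$-cycles on surfaces}, J. Math. Kyoto Univ. 9 (1969).

\bibitem{QZ24} C. Qiu and W. Zhang, \emph{Vanishing results in Chow groups for the modified diagonal cycles}, Tunis. J. Math. 6 (2024).

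\bibitem{Ra02} D. Ramakrishnan, \emph{Modularity of solvable Artin representations of $\mathrm{GO}(4)$-type}, Int. Math. Res. Not. 2002.

\bibitem{Ro80} A. Rojtman, \emph{The torsion of the group of $0$-cycles modulo rational equivalence}, Ann. of Math. 111 (1980).

\bibitem{SR99} S. Salamanca-Riba, \emph{On the unitary dual of real reductive Lie groups and the $A_{\mathfrak{q}}(\lambda)$ modules: the strongly regular case}, Duke Math. J. 96 (1999).

\bibitem{So78} C. Soul\'e, \emph{The cohomology of $\SL_3(\Zb)$}, Topology 17 (1978).

\bibitem{SZ15} B. Sun and C.-B. Zhu, \emph{Conservation relations for local theta correspondence}, J. Amer. Math. Soc. 28 (2015).

\bibitem{Wa85} J.-L. Waldspurger, \emph{Sur les valeurs de certaines fonctions $L$ automorphes en leur centre de sym\'etrie}, Compositio Math. 54 (1985).

\bibitem{YZZ09} X. Yuan, S.-W. Zhang and W. Zhang, \emph{The Gross--Kohnen--Zagier theorem over totally real fields}, Compos. Math. 145 (2009).

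\bibitem{Zh09} W. Zhang, \emph{Modularity of generating functions of special cycles on Shimura varieties}, Ph.D. thesis, Columbia University, 2009.

\end{thebibliography}

\end{document}
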